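\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbf{R}}
\newcommand{\T}{\mathbf{T}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\CF}{\mathcal{F}}
\newcommand{\CI}{\mathcal{I}}
\newcommand{\CK}{\mathcal{K}}
\newcommand{\CM}{\mathcal{M}}
\newcommand{\CE}{\mathcal{E}}
\newcommand{\CV}{\mathcal{V}}
\newcommand{\CH}{\mathcal{H}}
\newcommand{\dx}{\partial_x}
\newcommand{\eps}{\varepsilon}
\newcommand{\BMO}{\mathrm{BMO}}
\newcommand{\nn}[1]{[\![#1]\!]}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
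\newcommand{\scal}[1]{\langle #1\rangle}
\DeclareMathOperator{\Div}{div}

\begin{document}
\title{Rough Burgers systems with measurable coefficients}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Hairer used rough paths to solve systems of Burgers type, driven by space-time white noise,
with nonlinearity $f(u)+g(u)\dx u$, where $f\in\CC^1$ and $g\in\CC^3$. We show that
neither coefficient needs any regularity. Global strong existence and pathwise uniqueness hold for every
bounded measurable matrix field $g$ and every bounded initial condition, while $f$ may be
any distribution in the critical space $L^\infty+\Div\BMO$. The solution extends Hairer's and is
continuous under bounded weak convergence of the coefficients. We also allow unbounded
coefficients, and we prove reversibility with respect to diffusion measures whose drift is
only Lipschitz continuous.
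\end{abstract}

\section{Introduction}

We are concerned with the system of stochastic PDEs
\begin{equation}\label{e:main}
du=\dx^2u\,dt+f(u)\,dt+g(u)\,\dx u\,dt+\sigma\,dW(t)
\end{equation}
on the circle $\T=\R/2\pi\mathbf Z$. The unknown is $\R^n$-valued, $g$ takes values in the
$n\times n$ matrices, $\sigma\ne0$, and $W$ is a cylindrical Wiener process on $L^2(\T,\R^n)$.
As a function of $x$, a solution is only as regular as a Brownian path. Unless $g$ is a Jacobian
matrix, the product $g(u)\dx u$ therefore has no classical meaning.

Hairer \cite{Hai11} interpreted this product as a rough integral in the space variable. His main theorem gives a
unique local solution if $f\in\CC^1$, $g\in\CC^3$ and $u_0\in\CC^\beta$ with
$\beta\in(\frac13,\frac12)$. The solution is global if $g$ and all derivatives of $f$ and $g$ are bounded.
Once the noise has been lifted to a rough path his argument is deterministic, and so it makes no use of
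the regularising effect of the noise. For equations without the singular product, this
effect allows the drift to be any bounded measurable function \cite{Zvo74,Ver80,GP93}.
It is natural to ask whether the same is true of $g$.

We show that it is. Our main result, Theorem~\ref{t:main}, states that \eqref{e:main} has a
unique global strong solution whenever
\begin{equation}\label{e:range}
g\in L^\infty,\qquad f\in L^\infty+\Div\BMO,\qquad u_0\in L^\infty,
\end{equation}
for every $n$ and with no structural assumption. This solution is the limit of Hairer's solutions along
any smooth approximations of the coefficients that stay bounded in these spaces (Corollary~\ref{c:stab}).
Locally bounded measurable $f$ and $g$ give a unique maximal solution, which is global if
$|g(z)|=o(\sqrt{\log|z|})$ and $|f(z)|=o(|z|\log|z|)$ (Theorem~\ref{t:growth}).

Let us indicate where the difficulty lies. Formally, the difference $w$ of two solutions solves
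\[
\partial_tw=\dx^2w+\dx(Aw)+Bw,
\]
with $A$ bounded and $B$ of the form $\nabla f(u)+\nabla g(u)\dx u$. The oscillations of $u$ average
out the singularities of $\nabla f$ and $\nabla g$. Under \eqref{e:range}, power counting then gives
$B$ parabolic regularity $-1$ and $w$ regularity $1$, so that the product $Bw$ is exactly borderline.
If one keeps $J$ dyadic scales, one makes an error of size $2^{-J/4}$, and each scale may contribute
a quantity of order one to $B$. We will see that these contributions are controlled by the increments
of an approximate martingale and are square summable. Combined with an energy estimate for the
linear equation, this shows that errors are amplified only by a factor of order $\exp(J^{3/4})$, which is enough.

Three lines of earlier work are relevant. First, the theory of \eqref{e:main} has been extended to multiplicative
noise \cite{HW13} and to general approximation schemes \cite{HMW14}, and it is now part of the theories of regularity
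structures \cite{Hai14} and paracontrolled distributions \cite{GIP15}. Sauer and Steele \cite{SS26} recently proved global
existence for the scalar generalised KPZ equation by a comparison argument. All of these works
require several derivatives of the coefficients.

Second, there is the case $g=0$. The work closest to ours is that of Athreya, Butkovsky, L\^e and Mytnik
\cite{ABLM}. They prove strong well-posedness for $n=1$ and $f\in B^\beta_{q,\infty}$ with
$\beta-1/q\ge-1$ and $\beta>-1$, on the line as well as on an interval. These drifts all satisfy \eqref{e:range}:
write $f=(1-\Delta)\phi$ and use $B^{1/q}_{q,\infty}\subset\BMO$ for $q<\infty$.
On the circle, our theorem thus also extends their range to the endpoint $\Div\BMO$ and to systems.
Uniqueness in law holds for rougher drifts \cite{BM24}, and H\"older perturbations of Burgers equations
are studied in a Hilbert space setting in \cite{ABOS}. Third, for ordinary differential equations driven by
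fractional Brownian rough paths, the usual smoothness assumptions have been lowered by probabilistic arguments in
\cite{MM23,DGLL}. We know of no earlier uniqueness result for the non-gradient system \eqref{e:main} with
$g$ merely Lipschitz continuous, let alone discontinuous.

Several ingredients of the proof are borrowed. The decomposition of Section~\ref{s:multi} is a
hands-on version of L\^e's stochastic sewing \cite{Le20}, as used in \cite{ABLM}. Our class of solutions is a weighted
form of the one in \cite{ABLM}, and defining the drift by approximation goes back to \cite{BC01}.
The square function bound plays the role of Davie's estimate \cite{Dav07}. Logarithmic
distances between solutions are familiar from \cite{CDL08}, and testing a parabolic equation against a Hilbert
transform in time is an idea of Kaplan \cite{Kap66}.

Section~\ref{s:multi} sets up the decomposition of the nonlinearity and proves an a priori bound.
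In Section~\ref{s:sol} we define solutions and deduce well-posedness from a comparison estimate.
Section~\ref{s:rev} treats reversibility. The comparison estimate is proved in Section~\ref{s:comp},
using a deterministic bound which is established in the appendix.

\subsection{Notations}

We work on a filtered probability space satisfying the usual conditions, and $W$ is a cylindrical
Wiener process for the filtration $(\CF_t)$. We write $\|\cdot\|_p$ for the norm of $L^p(\Omega)$, always with
$2\le p<\infty$, and $|Y|_p=\sup_x\|Y(x)\|_p$ for a random field on $\T$. We fix $T>0$ and set
\[
\tau_j=2^{-j}T,\qquad t_j=(t-\tau_j)_+\qquad(j\ge0,\ t\in[0,T]).
\]
The heat semigroup $S_t=e^{t\dx^2}$ has kernel $p_t$ and satisfies $|\dx^lS_tY|_p\lesssim t^{-l/2}|Y|_p$. We put
\[
(\CK N)_t=\int_0^tS_{t-r}N_r\,dr,\qquad Z_{s,t}=\sigma\int_s^tS_{t-r}\,dW(r),\qquad Z_t=Z_{0,t}.
\]
Constants may always depend on $n$, $\sigma$, $T$ and the exponents involved.

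\section{Elements of a multiscale expansion}\label{s:multi}

\subsection{Coefficients}

A \emph{coefficient} is a triple $h=(f^0,F,g)$ of functions on $\R^n$, with values in $\R^n$, $\R^{n\times n}$
and $\R^{n\times n}$ respectively, such that
\[
\|h\|:=\|f^0\|_{L^\infty}+\|F\|_{\BMO}+\|g\|_{L^\infty}<\infty.
\]
It determines the drift $f=f^0+\Div F$. We call $h$ \emph{smooth} if $f$, $g$ and all their
derivatives are bounded. We write $h^k\rightharpoonup h$ if $\sup_k\|h^k\|<\infty$ and $(f^k,g^k)\to(f,g)$
as distributions. By mollification, every coefficient is such a limit of smooth ones.

The vector $Z_{s,t}(x)$ has covariance $\rho(t-s)I$, where $\rho(\tau)=\sigma^2\int_0^\tau p_{2r}(0)\,dr$.
Both $\rho(\tau)$ and $\rho(\tau)-\rho(\tau/2)$ are comparable to $\sqrt\tau$ on $(0,T]$. Let $P_r$ be
convolution with the centred Gaussian law of covariance $rI$ on $\R^n$. For a tempered distribution
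$\phi$ on $\R^n$, set $\phi_\tau=P_{\rho(\tau)}\phi$. If $h^k\rightharpoonup h$, then
$(f^k_\tau,g^k_\tau)\to(f_\tau,g_\tau)$ pointwise and boundedly for each $\tau>0$.

By the John--Nirenberg inequality, $P_r(|h-P_rh(z)|^q)(z)\lesssim\|h\|^q$ for each $1\le q<\infty$, uniformly
in $r$ and $z$. Setting $\CV_\tau=(|h|^2)_\tau-|h_\tau|^2$, we obtain
\begin{equation}\label{e:h}
|\nabla^lh_\tau|\lesssim\tau^{-l/4}\|h\|\quad(l\ge1),\qquad
0\le\CV_\tau\lesssim\|h\|^2,\qquad|\nabla\CV_\tau|\lesssim\tau^{-1/4}\|h\|^2.
\end{equation}
Indeed, none of the left hand sides changes when a constant is added to $h$. We may therefore
assume that $h_\tau$ vanishes at the point considered, and differentiate the Gaussian kernel.

\subsection{Admissible processes}

For a continuous random field $v$ on $[0,T]\times\T$ with $v_0=0$, and for $\gamma\in(\frac12,\frac34]$, let
\[
\nn v_{\gamma,p}=\sup_{0\le s<t\le T}\frac{|v_t-S_{t-s}v_s|_p}{(t-s)^\gamma\,t^{1/2-\gamma}}.
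\]
This quantity increases with $\gamma$.

\begin{definition}
A process $u$ is \emph{admissible}, with deterministic initial condition $u_0\in L^\infty$, if
$u_t=S_tu_0+Z_t+v_t$, where $v$ is continuous and adapted, $v_0=0$, and for some $\gamma\in(\frac12,\frac34]$
one has $\nn v_{\gamma,p}<\infty$ for every $p$.
\end{definition}

The letter $v$, with the same decorations as $u$, always denotes this remainder. For $j\ge1$, put
\[
U^j_t=S_{t-t_j}v_{t_j}-S_{t-t_{j-1}}v_{t_{j-1}},
\]
which vanishes for $t\le\tau_j$.

\begin{lemma}\label{l:v}
If $K=\nn v_{\gamma,p}<\infty$, then
\begin{gather}
|\dx^lU^j_t|_p\lesssim K\tau_j^{\gamma-l/2}t^{1/2-\gamma}\quad(l\ge0),\label{e:U}\\
|v_t|_p+|\dx v_t|_p\lesssim K,\qquad|v_t-v_s|_p\lesssim K|t-s|^{1/2}.\label{e:v}
\end{gather}
The series $v_t=\sum_jU^j_t$ converges in $L^p(\Omega,\CC^1)$, with partial sums of norm $O(Kt^{-1/(2p)})$.
\end{lemma}

\begin{proof}
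For $t>\tau_j$ we have $U^j_t=S_{\tau_j}(v_{t_j}-S_{t_j-t_{j-1}}v_{t_{j-1}})$. Considering the cases
$t\ge2\tau_j$ and $t<2\tau_j$ separately gives \eqref{e:U}. The partial sums equal $S_{t-t_j}v_{t_j}$ and
tend to $v_t$. Summing \eqref{e:U} over $\tau_j<t$ gives the first bound in \eqref{e:v}. The last
claim follows in the same way from $\|U\|_{\CC^1}\lesssim\|U\|_{W^{1,p}}^{1-1/p}\|U\|_{W^{2,p}}^{1/p}$.
For the time increment, use $|S_{t-s}v_s-v_s|_p\lesssim(t-s)^{1/2}|\dx v_s|_p$.
\end{proof}

\begin{remark}\label{r:up}
By \eqref{e:v} and Kolmogorov's criterion, for large $p$ the quantity $\nn v_{\gamma,p}$ controls a
space-time H\"older norm of $v$ in $L^p(\Omega)$. Suppose that $\sup_k\nn{v^k}_{\gamma,p}<\infty$ for all $p$ and that
$v^k$ converges in probability in $L^2([0,T]\times\T)$. By interpolation, it then converges in
$L^p(\Omega,\CC([0,T]\times\T))$ for all $p$, and the limit obeys the same bounds.
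\end{remark}

Cancellations in time will come from the following observation.

\begin{lemma}\label{l:mart}
Let $(Y_r)_{r\le T}$ be measurable and adapted, with $\E(Y_r\,|\,\CF_{(r-\tau)_+})=0$. Then
$\|\int_0^TY_r\,dr\|_p^2\lesssim\tau\int_0^T\|Y_r\|_p^2\,dr$.
\end{lemma}

\begin{proof}
Extend $Y$ by zero and write the integral as $\int_0^\tau\sum_{m\ge0}Y_{r+m\tau}\,dr$. The summands are
martingale differences, so Burkholder's inequality bounds the norm of the sum by
$C(\sum_m\|Y_{r+m\tau}\|_p^2)^{1/2}$. Now apply the Cauchy--Schwarz inequality in $r$.
\end{proof}

\subsection{Expansion of the nonlinearity}\label{s:exp}

For admissible $u$ and $j\ge0$, define
\begin{equation}\label{e:N}
X^j_t=S_{t-t_j}u_{t_j},\qquad N^j_h(u)_t=f_{t-t_j}(X^j_t)+g_{t-t_j}(X^j_t)\,\dx X^j_t,\qquad
\CI^j_h(u)=\CK N^j_h(u).
\end{equation}
These are classical expressions. One can think of $N^j_t$ as the prediction of the nonlinearity made at time
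$t_j$ by someone who believes that $u$ follows the linear equation from then on.

Let $j\ge1$ and $t>\tau=\tau_j$. We have
\[
X^j_t=Y^j_t+U^j_t,\qquad Y^j_t:=X^{j-1}_t+\zeta,\qquad\zeta:=S_\tau Z_{t_{j-1},t_j}.
\]
The Gaussian field $\zeta$ is independent of $\CF_{t_{j-1}}$, and $\zeta(x)$ has covariance
$(\rho(t-t_{j-1})-\rho(\tau))I$. Its components are independent and stationary in $x$, so
$\dx\zeta(x)$ is independent of $\zeta(x)$. It follows that
\[
\E\bigl(f_\tau(Y^j_t)+g_\tau(Y^j_t)\dx Y^j_t\,\big|\,\CF_{t_{j-1}}\bigr)=N^{j-1}_t.
\]
Hence $N^j-N^{j-1}=M^j+R^j$, where $\E(M^j_t\,|\,\CF_{t_{j-1}})=0$ and
\begin{equation}\label{e:MR}
\begin{aligned}
M^j&=f_\tau(Y^j)+g_\tau(Y^j)\dx Y^j-N^{j-1},\\
R^j&=f_\tau(X^j)-f_\tau(Y^j)+\bigl(g_\tau(X^j)-g_\tau(Y^j)\bigr)\dx Y^j+g_\tau(X^j)\dx U^j.
\end{aligned}
\end{equation}
For $t\le\tau_j$ we have $N^j_t=N^{j-1}_t$ and we set $M^j_t=R^j_t=0$. Almost surely, $M^j$ and $R^j$ are bounded functions.

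Write $Z^j_t=S_{t-t_j}Z_{t_j}$. The It\^o isometry gives $|\dx Z^j_t|_p\lesssim\tau_j^{-1/4}$. Together with
Lemma~\ref{l:v}, this shows that for $t>\tau_j$
\begin{equation}\label{e:grad}
|\dx X^j_t|_p+|\dx Y^j_t|_p\lesssim\tau_j^{-1/4}+t^{-1/2}\lesssim\tau_j^{-1/4}t^{-1/4}.
\end{equation}
By \eqref{e:h}, \eqref{e:U} and H\"older's inequality, we deduce that
\begin{equation}\label{e:MRbound}
|M^j_t|_p\lesssim\tau_j^{-1/4}t^{-1/4},\qquad|R^j_t|_p\lesssim(\tau_j/t)^{\gamma-1/2}t^{-1/4}.
\end{equation}
The constant in \eqref{e:grad} depends only on $\|u_0\|_{L^\infty}$ and $\nn v_{\gamma,p}$, and those in
\eqref{e:MRbound} only on $\|u_0\|_{L^\infty}$, $\nn v_{\gamma,2p}$ and $\|h\|$.

\subsection{An a priori bound}

\begin{proposition}\label{p:apriori}
Let $h$ be a coefficient and let $u$ be admissible.
\begin{enumerate}
\item[(a)] For every $p$ we have $\sup_k\nn{\CI^k_h(u)}_{3/4,p}<\infty$, and $\CI^k_h(u)$ converges in
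$L^p(\Omega,\CC([0,T]\times\T))$ to a limit $\CI_h(u)=\CI^\infty_h(u)$. With constants as in \eqref{e:MRbound},
\begin{equation}\label{e:tail}
\sup_t|\CI^k_h(u)_t-\CI^j_h(u)_t|_p\lesssim\tau_j^{\gamma-1/2},\qquad j\le k\le\infty.
\end{equation}
\item[(b)] Let $G\ge1$ satisfy $\|F\|_{\BMO}+\|g\|_{L^\infty}\le G$ and $|f^0(z)|\le G^2(1+|z|)$.
If $v=\CI^k_h(u)$ for some $k\le\infty$, then $\nn v_{3/4,p}\le Ce^{CG^2}$, where $C$ depends on $p$
and $\|u_0\|_{L^\infty}$ but not on $h$, $G$ or $k$.
\end{enumerate}
\end{proposition}

\begin{proof}
Take $G$ as in (b), and put
\[
K=\nn v_{\gamma,p},\qquad D(t)=\sup_{r\le t}\bigl(G|v_r|_p+|\dx v_r|_p\bigr)<\infty.
\]
Implicit constants in this proof do not depend on $G$ or $K$. Split $N^j=\hat N^j+Q^j$, where
\[
\hat N^j_t=\Div F_{t-t_j}(X^j_t)+g_{t-t_j}(X^j_t)\,\dx Z^j_t.
\]
The term $Q^j$ consists of the contributions of $f^0$ and of $\dx(S_tu_0+S_{t-t_j}v_{t_j})$. Therefore
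\begin{equation}\label{e:Q}
|Q^j_t|_p\lesssim G^2t^{-1/2}+GD(t),\qquad|\hat N^j_t|_p\lesssim G(\tau_j\wedge t)^{-1/4}.
\end{equation}
Since $Z^j_t=Z^{j-1}_t+\zeta$, the computation leading to \eqref{e:MR} gives
$\hat N^j-\hat N^{j-1}=\hat M^j+\hat R^j$. Both terms vanish for $t\le\tau_j$, the term $\hat M^j_t$ is centred given
$\CF_{t_{j-1}}$, and
\[
|\hat M^j_t|_p\lesssim G\tau_j^{-1/4},\qquad
|\hat R^j|\lesssim G\bigl(\tau_j^{-1/4}+|\dx Z^j|\bigr)\bigl(1\wedge\tau_j^{-1/4}|U^j|\bigr).
\]
Fix $\theta<1$ with $\theta(\gamma-\frac14)>\frac14$. We use $1\wedge a\le a^\theta$ and H\"older's inequality,
placing the Gaussian factor in $L^{p/(1-\theta)}$, to get
\[
\sum_j|\hat R^j_t|_p\lesssim G\sum_{\tau_j<t}\tau_j^{-1/4}\bigl(K\tau_j^{\gamma-1/4}t^{1/2-\gamma}\bigr)^\theta
\lesssim GK^\theta t^{-1/4}.
\]
Given $s<t$ and $k<\infty$, let $i$ be the largest index $i\le k$ with $\tau_i\ge t-s$. Expand
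$\hat N^k=\hat N^i+\sum_{i<j\le k}(\hat M^j+\hat R^j)$ and apply Lemma~\ref{l:mart} to each $\hat M^j$. This gives
\[
\Bigl|\int_s^tS_{t-r}\hat N^k_r\,dr\Bigr|_p\lesssim G(1+K^\theta)(t-s)^{3/4}
+G\sum_{i<j\le k}\tau_j^{1/4}(t-s)^{1/2}\lesssim G(1+K^\theta)(t-s)^{3/4}.
\]
Thus $\nn{\CK\hat N^k}_{3/4,p}\lesssim G(1+K^\theta)$. Since $\int_s^tr^{-1/2}dr\le2(t-s)^{3/4}t^{-1/4}$, it follows from
\eqref{e:Q} that
\begin{equation}\label{e:Ibound}
\nn{\CI^k_h(u)}_{3/4,p}\lesssim G^2(1+K^\theta)+GD(T).
\end{equation}
The bound \eqref{e:tail} follows by summing \eqref{e:MRbound}, after applying Lemma~\ref{l:mart} to $M^j$.
With Remark~\ref{r:up}, this proves (a) and extends \eqref{e:Ibound} to $k=\infty$.

In the situation of (b), part (a) allows us to take $\gamma=\frac34$. Apply \eqref{e:v} to $\CK\hat N^k$ and
\eqref{e:Q} to $\CK Q^k$. We find
\[
D(t)\lesssim G^3(1+K^\theta)+G\int_0^t\bigl(G+(t-r)^{-1/2}\bigr)D(r)\,dr.
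\]
This also holds for $k=\infty$, because a bound on $|\dx v_t|_p$ is a Lipschitz bound on
$x\mapsto v_t(x)\in L^p(\Omega)$ and so passes to the limit. After multiplication by $e^{-CG^2t}$ with $C$ large,
the integral can be absorbed, and $D(T)\lesssim G^3e^{CG^2T}(1+K^\theta)$. Then \eqref{e:Ibound} gives
$K\lesssim e^{C'G^2}(1+K^\theta)$. Since $K<\infty$ and $\theta<1$, the claim follows.
\end{proof}

\section{Solutions and their well-posedness}\label{s:sol}

We first check that $\CI_h(u)$ is the right interpretation of the nonlinearity, using standard facts on Gaussian rough paths
from \cite{FV10}. Fix $\alpha\in(\frac13,\frac12)$. The components of $Z_t$ are independent, and the
second derivative of their spatial covariance is the finite measure $\frac{\sigma^2}2(p_{2t}-\delta_0)$. Hence
$Z_t$ has a canonical $\alpha$-H\"older geometric lift, which is the limit of the lifts of its
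mollifications and has all moments bounded uniformly in $t$. If $u$ is admissible, then $u_t-Z_t\in\CC^1$ for $t>0$,
so translation defines a lift $\mathbf u_t$ of $u_t$. The product in \cite{Hai11} is the rough integral against $\mathbf u_t$.

\begin{proposition}\label{p:nonlin}
Let $u$ be admissible. If $h$ is smooth, then for all $\chi\in\CC^\infty_c((0,T)\times\T)$,
\begin{equation}\label{e:weak}
\scal{(\partial_t-\dx^2)\CI_h(u),\chi}
=\int_0^T\Bigl(\int_\T\chi_tf(u_t)\,dx+\int_\T\chi_t\,g(u_t)\,d\mathbf u_t\Bigr)dt.
\end{equation}
For arbitrary coefficients, $h^k\rightharpoonup h$ implies $\CI_{h^k}(u)\to\CI_h(u)$ in
$L^p(\Omega,\CC([0,T]\times\T))$.
\end{proposition}

\begin{proof}
The field $Z_t-Z^j_t=Z_{t_j,t}$ is centred, independent of $\CF_{t_j}$, and has independent components. So the
increments and L\'evy areas of $Z^j_t$ are the conditional expectations of those of $Z_t$ given $\CF_{t_j}$.
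By Jensen's inequality, martingale convergence and interpolation in $\alpha$, the lift of $Z^j_t$ converges to
that of $Z_t$, with uniformly bounded moments. By Lemma~\ref{l:v}, $X^j_t-Z^j_t\to u_t-Z_t$ in $L^p(\Omega,\CC^1)$,
with bounds that are locally uniform in $t>0$. Also, $(f_\tau,g_\tau)\to(f,g)$ uniformly with all derivatives.
Translation and rough integration are continuous and polynomially bounded. Therefore
$\scal{N^j_h(u),\chi}$ converges in $L^1(\Omega)$ to the right hand side of \eqref{e:weak}.

If $h^k\rightharpoonup h$, then $\CI^j_{h^k}(u)\to\CI^j_h(u)$ in $L^2(\Omega\times[0,T]\times\T)$ for fixed $j$, by dominated
convergence. The bounds \eqref{e:tail} and \eqref{e:Ibound} are uniform along the sequence, so we conclude by Remark~\ref{r:up}.
\end{proof}

Thus $h\mapsto\CI_h(u)$ is the only continuous extension of the rough path interpretation. In particular it
depends on $h$ only through $(f,g)$, and it does not depend on the scales $\tau_j$ or on $T$.

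\begin{definition}\label{d:sol}
A \emph{solution} to \eqref{e:main} is an admissible process $u$ such that $v=\CI_h(u)$.
\end{definition}

\begin{remark}
If $f$ is a bounded Borel function and $g=D\Phi$ with $\Phi$ Lipschitz, then
$\CI_h(u)=\CK(f(u)+\dx\Phi(u))$, so this is the usual mild formulation. To see this from
Proposition~\ref{p:nonlin}, mollify $\Phi$ and use a monotone class argument for $f$.
\end{remark}

\subsection{Strong existence and pathwise uniqueness}

\begin{theorem}\label{t:main}
Let $\sigma\ne0$, $g\in L^\infty$, $f\in L^\infty+\Div\BMO$ and $u_0\in L^\infty$. For every $T>0$,
equation \eqref{e:main} has a solution on $[0,T]$ which is adapted to the augmented filtration of $W$.
Any two solutions with the same $u_0$ and $W$ are indistinguishable. If $h$ is smooth and
$u_0\in\CC^\beta$ with $\beta\in(\frac13,\frac12)$, the solution is the one constructed in \cite{Hai11}.
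\end{theorem}

The heart of the matter is the next estimate, whose proof is given in Section~\ref{s:comp}.
For $\vartheta\in[0,T]$ we write $L^2_\vartheta=L^2([0,\vartheta]\times\T)$.

\begin{proposition}\label{p:comp}
Let $u,\bar u$ be admissible, let $k,\bar k\le\infty$, and let $\vartheta\le T$ be a random time such that
$v=\CI^k_h(u)$ and $\bar v=\CI^{\bar k}_{\bar h}(\bar u)$ on $[0,\vartheta]$. Assume that $\|h\|$, $\|u_0\|_{L^\infty}$,
$\nn v_{3/4,36}$ and their barred counterparts are at most $L$. If $J$ is an integer with $1\le J\le k\wedge\bar k$ and
\[
\eps\ge2^{-J/4}+\|u_0-\bar u_0\|_{L^2}+\E\bigl\|t^{3/8}N^J_{h-\bar h}(\bar u)\bigr\|_{L^2_\vartheta},
\]
then
\begin{equation}\label{e:log}
\E\log\bigl(1+\eps^{-1}\|u-\bar u\|_{L^2_\vartheta}\bigr)\le C_LJ^{3/4}.
\end{equation}
\end{proposition}

When $\eps=C2^{-J/4}$, Markov's inequality turns this into
\begin{equation}\label{e:prob}
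\PP\bigl(\|u-\bar u\|_{L^2_\vartheta}>C2^{-J/8}\bigr)\lesssim J^{-1/4}.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{t:main}]
Every solution has $\nn v_{3/4,36}<\infty$ by Proposition~\ref{p:apriori}. Uniqueness follows by letting
$J\to\infty$ in \eqref{e:prob}.

For finite $k$, consider the delay equation $v^k=\CI^k_h(u^k)$. The function $N^k_h(u)_t$ depends only on $u_{t_k}$ and
is bounded by $C_k(t^{-1/2}+\|u_{t_k}\|_{L^\infty})$. The equation is therefore solved explicitly on
successive intervals of length $\tau_k$, and its solution is admissible and adapted to $W$. By
Proposition~\ref{p:apriori}(b), $\nn{v^k}_{3/4,p}$ is bounded in $k$ for every $p$. By \eqref{e:prob} with
$J=k\wedge\bar k$, the sequence is Cauchy in probability in $L^2_T$. By Remark~\ref{r:up}, it converges in
$L^p(\Omega,\CC([0,T]\times\T))$ to the remainder $v$ of an admissible process $u$. For fixed $j$ we have
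$\CI^j_h(u^k)\to\CI^j_h(u)$, so \eqref{e:tail} gives $\sup_t|v_t-\CI^j_h(u)_t|_p\lesssim\tau_j^{1/4}$.
Hence $u$ is a solution.

For the last claim, let $\psi$ be the stationary solution of $d\psi=(\dx^2-1)\psi\,dt+\sigma\,dW$, which is the
reference process in \cite{Hai11}. Then $u_t-\psi_t=S_t(u_0-\psi_0)+(\CK\psi)_t+v_t$ is continuous, and it belongs to
$L^1([0,T],\CC^1)$ by Lemma~\ref{l:v}. Since $\psi_t-Z_t\in\CC^1$, the canonical lift of $\psi_t$ is a translate of that of
$Z_t$. So \eqref{e:weak} says that $u$ is a weak solution in the sense of \cite[Section~3]{Hai11}.
It belongs to $\CC([0,T],\CC^{\beta'})$ for $\frac13<\beta'<\beta$, and it is shown there that such solutions are unique.
\end{proof}

\begin{remark}
The theorem is probabilistic. Uniqueness holds among admissible processes, and we do not assert that the
solution is a continuous function of a rough path. Nor do we show that pathwise uniqueness fails below \eqref{e:range}.
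For SDEs with time-dependent drift, the analogous threshold is sharp \cite{HCR26}.
\end{remark}

\subsection{Dependence on the data}

\begin{corollary}\label{c:stab}
Let $h^k\rightharpoonup h$, and let $u_0^k$ be bounded in $L^\infty$ and converge to $u_0$ in $L^2$. Then the solutions
satisfy $v^k\to v$ in $L^p(\Omega,\CC([0,T]\times\T))$ for every $p$. Moreover, two solutions with the same
coefficient and with $\|u_0-\bar u_0\|_{L^2}\le\eps\le\frac12$ satisfy
\[
\E\log\bigl(1+\eps^{-1}\|u-\bar u\|_{L^2_T}\bigr)\le C|\log\eps|^{3/4},
\]
where $C$ depends only on bounds for $\|h\|$, $\|u_0\|_{L^\infty}$ and $\|\bar u_0\|_{L^\infty}$.
\end{corollary}

\begin{proof}
For fixed $J$, dominated convergence gives $\E\|t^{3/8}N^J_{h^k-h}(u)\|_{L^2_T}\to0$. By Proposition~\ref{p:apriori}(b),
the bound \eqref{e:prob} therefore applies to $u^k-u$ for all large $k$, with $C=2$. Let $J\to\infty$ and use Remark~\ref{r:up}.
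For the second claim, use \eqref{e:log} with $2\eps$ in place of $\eps$ and $J=\lceil4\log_2(1/\eps)\rceil$.
\end{proof}

\subsection{Unbounded coefficients}

\begin{theorem}\label{t:growth}
Let $f$ and $g$ be locally bounded measurable functions and let $u_0\in L^\infty$. There is a unique process $u$,
defined up to the explosion time of its supremum norm, with the following property. For every $R>\|u_0\|_{L^\infty}$ and all bounded
functions that agree with $f,g$ on $\{|z|\le R+1\}$, it coincides with the corresponding solution from
Theorem~\ref{t:main} until $\|u_t\|_{L^\infty}$ reaches $R$.

There is no explosion if, for some increasing function $G\ge1$,
\begin{equation}\label{e:growth}
|g(z)|\le G(|z|),\qquad|f(z)|\le G(|z|)^2(1+|z|),\qquad G(r)^2=o(\log r)\ \text{ as }r\to\infty.
\end{equation}
If $(f^k,g^k)$ satisfy \eqref{e:growth} with the same $G$ and converge to $(f,g)$ as distributions, and if
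$u_0^k\to u_0$ uniformly, then $u^k\to u$ in probability, uniformly on $[0,T]\times\T$.
\end{theorem}

\begin{proof}
Let $h,\bar h$ be coefficients with $F=\bar F=0$ which agree on $\{|z|\le R+1\}$. Let $u,\bar u$ be their solutions, and let
$\vartheta$ be the first time at which $\|\bar u_t\|_{L^\infty}$ reaches $R$, capped at $T$.
For $t\le\vartheta$ and $\tau=\tau_J\wedge t$, we have $|\bar X^J_t|\le R$ and $|\dx\bar X^J_t|\lesssim R\tau^{-1/2}$.
The Gaussian tail bound gives
\[
|N^J_{h-\bar h}(\bar u)_t|\lesssim\tau^{-1/2}e^{-c/\sqrt\tau}\lesssim2^{-J/4}.
\]
By \eqref{e:prob}, $u=\bar u$ on $[0,\vartheta]$. The solutions $u^R$ for the coefficients
$(f,g)\mathbf 1_{|z|\le R+1}$ can therefore be glued together, which proves the first claim.

Under \eqref{e:growth}, Proposition~\ref{p:apriori}(b) and Remark~\ref{r:up} give
\[
\PP\Bigl(\sup_{t\le T}\|u^R_t\|_{L^\infty}\ge R\Bigr)\le CR^{-1}e^{CG(R+1)^2}\longrightarrow0\qquad(R\to\infty).
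\]
This excludes explosion. The bound is uniform in $k$, so the last claim follows by applying Corollary~\ref{c:stab} to
the truncated coefficients.
\end{proof}

\section{Reversibility}\label{s:rev}

Equation \eqref{e:main} arises in path sampling \cite{HSV07}. Let $\nu$ be the centred Gaussian measure on $\CC(\T,\R^n)$ with
covariance $(1-\dx^2)^{-1}$. For Lipschitz functions $\mathsf F\colon\R^n\to\R$ and $\mathsf G\colon\R^n\to\R^n$, set
\[
\Xi(X)=\int_0^{2\pi}\mathsf G(X_x)\cdot dX_x+\int_0^{2\pi}\bigl(\tfrac12\Div\mathsf G+\mathsf F\bigr)(X_x)\,dx,
\]
where the first integral is an It\^o integral under $\nu$. Let $\mu$ be the probability measure proportional to $e^\Xi\nu$, and consider
\eqref{e:main} with
\begin{equation}\label{e:grad-sys}
\sigma=\sqrt2,\qquad f(z)=\nabla\mathsf F(z)-z,\qquad g_{il}=\partial_i\mathsf G_l-\partial_l\mathsf G_i.
\end{equation}
Hairer \cite[Section~4]{Hai11} proved that the solution is a Markov process, reversible for $\mu$, if $\mathsf G$ is bounded and
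$\mathsf F,\mathsf G$ are smooth with bounded derivatives of all orders. One derivative is in fact enough.

\begin{theorem}
Let $\mathsf F$ and $\mathsf G$ be Lipschitz continuous, with $\mathsf G$ bounded. Then \eqref{e:main} with \eqref{e:grad-sys} defines a
Feller Markov process on $\CC(\T,\R^n)$ which is reversible with respect to $\mu$.
\end{theorem}

\begin{proof}
Let $\mathsf F^k,\mathsf G^k$ be mollifications. Hairer's theorem applies to them, and gives Markov semigroups $\mathsf P^k_t$ that are reversible
for measures $\mu^k$. By Theorem~\ref{t:main} and a smooth cutoff, his solutions are those of Theorem~\ref{t:growth}.
For bounded continuous $\phi$, let $\mathsf P_t\phi(y)=\E\phi(u_t)$ with $u_0=y$. By Theorem~\ref{t:growth}, $\mathsf P_t\phi$ is continuous, and
$\mathsf P^k_t\phi(y^k)\to\mathsf P_t\phi(y)$ whenever $y^k\to y$. Taking smooth $u_0^k\to u_0$, we can pass to the limit in
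$\E(\phi(u^k_{s+t})\,|\,\CF_s)=\mathsf P^k_t\phi(u^k_s)$. This proves the Markov property.

Under $\nu$, and given $X_0$, the process $X$ is an Ornstein--Uhlenbeck bridge. Thus $dX=\mathsf b\,dx+d\mathsf B$, where $\mathsf B$ is a Brownian motion and
\[
\mathsf b_x=\frac{X_0-\cosh(2\pi-x)X_x}{\sinh(2\pi-x)},\qquad\E|\mathsf b_x|\lesssim(2\pi-x)^{-1/2}.
\]
By Fernique's theorem, $\int|\mathsf b|\,dx$ and $\sup|X|$ have all exponential moments. The martingales
$\int\mathsf G^k(X)\cdot d\mathsf B$ have uniformly bounded brackets, and the functions $\Div\mathsf G^k$ are uniformly bounded.
Hence $e^{\Xi^k}$ is bounded in $L^2(\nu)$. Each $X_x$ has a density, so $\Xi^k\to\Xi$ in probability.
It follows that $\mu$ is well defined and that $\mu^k\to\mu$ in total variation. We can therefore pass to the limit in
$\int\chi\,\mathsf P^k_t\phi\,d\mu^k=\int\phi\,\mathsf P^k_t\chi\,d\mu^k$ for bounded continuous $\phi$ and $\chi$.
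\end{proof}

\section{Comparison of two solutions}\label{s:comp}

It remains to prove Proposition~\ref{p:comp}. Throughout this section $\gamma=\frac34$, and constants may depend on $L$.
In the first two subsections, $h$ is any coefficient and $u$ any admissible process with
$\|h\|,\|u_0\|_{L^\infty},\nn v_{3/4,36}\le L$. We do not assume that $u$ solves an equation.

\subsection{A square function bound}

Set $c^j(t,x)=0$ for $t\le\tau_j$, and otherwise
\[
c^j(t,x)=\sup_z\sum_{l=1}^3\tau_j^{l/4}|\nabla^lh_{\tau_j}(z)|,
\]
where $z$ runs over the segment joining $Y^j_t(x)$ to $X^j_t(x)$. By \eqref{e:h}, $c^j\lesssim1$.

\begin{lemma}\label{l:square}
For every $q\ge2$ we have $\sup_{t,x}\sum_{j\ge1}\E\,c^j(t,x)^q\lesssim1$.
\end{lemma}

\begin{proof}
It suffices to treat $q=2$. For $l\ge1$, the derivative $r^{l/2}\nabla^lP_r\phi$ is obtained by integrating $\phi$ against
Hermite polynomials of mean zero. By the Cauchy--Schwarz inequality,
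$r^l|\nabla^lP_r\phi|^2\lesssim P_r|\phi|^2-|P_r\phi|^2$. With $\phi=h_{\tau_{j+1}}$ and
$r=\rho(\tau_j)-\rho(\tau_{j+1})$, this reads
\[
\tau_j^{l/2}|\nabla^lh_{\tau_j}|^2\lesssim\CV_{\tau_j}-P_r\CV_{\tau_{j+1}}.
\]
Fix $(t,x)$ with $t>\tau_j$, and evaluate this at $X^j=X^j_t(x)$. The increment $Y^{j+1}-X^j$ is independent of $X^j$ and has covariance $rI$, so
$\E P_r\CV_{\tau_{j+1}}(X^j)=\E\CV_{\tau_{j+1}}(Y^{j+1})$. By \eqref{e:U},
\[
\tau_j^{-1/4}\bigl(|U^j_t|_2+|U^{j+1}_t|_2\bigr)\lesssim\tau_j^{1/2}t^{-1/4}\le\tau_j^{1/4}.
\]
By \eqref{e:h}, this bounds the cost of replacing $Y^{j+1}$ by $X^{j+1}$. It also bounds the cost of passing from $X^j$ to the whole segment in the
definition of $c^j$. Hence
\[
\E(c^j)^2\le C\bigl(\E\CV_{\tau_j}(X^j)-\E\CV_{\tau_{j+1}}(X^{j+1})\bigr)+C'\tau_j^{1/4}.
\]
The sum over $\tau_j<t$ telescopes, and $0\le\CV_\tau\lesssim1$.
\end{proof}

\subsection{Bounds in a norm of regularity $-1$}

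Let $M$ be a bounded function on $[0,T]\times\T$, extended by zero to all times. Define
\begin{equation}\label{e:beta}
\begin{gathered}
(\Pi_iM)_t=\frac1{\tau_i}\int_{t-\tau_i}^tS_{\tau_i}M_r\,dr,\qquad b_i=\tau_i^{1/2}\,\Pi_iM,\\
\beta_M(t)^2=\sum_{i\ge0}\bigl(\|b_i(t)\|_{L^4(\T)}^2+\|b_i(t-\tau_i)\|^2_{L^4(\T)}\bigr).
\end{gathered}
\end{equation}
For each $t$ this is a seminorm in $M$, and $\beta_M$ is supported in $[0,3T]$.

Let $(f',g')$ be a pair of arrays whose entries are fixed linear combinations of first derivatives of
the entries of $f$ and of $g$, respectively. The definitions \eqref{e:N} and \eqref{e:MR} apply to this pair without change.
We denote the resulting terms by $N'^j$, $M'^j$ and $R'^j$.

\begin{lemma}\label{l:neg}
For $1\le J\le k<\infty$, let $M=\sum_{J<j\le k}M^j$, $M'=\sum_{j=1}^JM'^j$ and $R'=\sum_{j=1}^JR'^j$. Then
\[
\|\beta_M\|_{L^3(\Omega\times\R)}\lesssim2^{-J/4},\qquad
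\E\int\bigl(\beta_{M'}(t)^3+\|R'_t\|_{L^2(\T)}^{3/2}\bigr)\,dt\lesssim J^{5/6}.
\]
\end{lemma}

\begin{proof}
We treat the two pairs together, writing $(\tilde f,\tilde g)$ and $\tilde M^j$ for either. Put $m=0$ and $c=1$ for
$(f,g)$, and put $m=1$ and $c=c^j$ for $(f',g')$. For $t>\tau=\tau_j$, on the segment from $Y^j$ to $X^j$,
\begin{equation}\label{e:order}
\tau^{1/4}|\nabla^l\tilde f_\tau|+|\nabla^l\tilde g_\tau|\lesssim\tau^{-(l+m)/4}\,c,\qquad l=0,1.
\end{equation}
Set
\[
\eta=\tau^{-m/4}\,c\,\bigl(\tau^{-1/4}+|\dx Y^j|\bigr),\qquad a^j(t,x)=\tau^{1/2}\|\eta(t,x)\|_4\,\mathbf 1_{\tau<t\le T}.
\]
We claim that, for every bounded deterministic function $\chi$ of space and time,
\begin{equation}\label{e:two}
\|\tilde M^j_t(x)\|_4\lesssim\tau_j^{-1/2}a^j(t,x),\qquad
\|\scal{\tilde M^j,\chi}\|_4\lesssim\tau_j^{1/4}\|\chi a^j\|_{L^2_T}.
\end{equation}
The first bound holds because $\tilde M^j$ is the centred version of a quantity bounded by $C\eta$.

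For the second, fix $t$ and condition on $\CF_{t_{j-1}}$. Then $\int\chi_t\tilde M^j_t\,dx$ is a centred
smooth functional of the increments of $W$ on $[t_{j-1},t_j]$. Its Malliavin derivative at $(r,y)$ is a sum of terms of the form
\[
\sigma\int\chi_t(x)\Bigl[\bigl(\nabla\tilde f_\tau(Y^j)+\nabla\tilde g_\tau(Y^j)\dx Y^j\bigr)(x)\,p_{t-r}(x-y)
+\tilde g_\tau(Y^j)(x)\,\dx p_{t-r}(x-y)\Bigr]dx.
\]
Since $t-r\ge\tau$, its norm in $L^2(dy)$ is at most $C\tau^{-1/4}\|\chi_t\eta_t\|_{L^2(\T)}$ by \eqref{e:order}.
Also $t_j-t_{j-1}\le\tau$. The Clark--Ocone formula and the inequalities of Burkholder and Minkowski therefore give
\[
\Bigl\|\int\chi_t\tilde M^j_t\,dx\Bigr\|_4\lesssim\tau^{1/2}\tau^{-1/4}\bigl\|\chi_t\|\eta_t\|_4\bigr\|_{L^2(\T)}
=\tau^{-1/4}\|\chi_ta^j_t\|_{L^2(\T)}.
\]
Lemma~\ref{l:mart} gains another factor $\tau^{1/2}$ from the time integral, which proves \eqref{e:two}.

Let $\|\cdot\|_*$ be the norm of $L^3(\R,L^4(\T\times\Omega))$. The operator $\Pi_i$ is convolution with a
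probability density that is bounded by $C\tau_i^{-3/2}$. For $i\ge j$, the first bound in \eqref{e:two} gives
$\|\tau_i^{1/2}\Pi_i\tilde M^j\|_*\lesssim(\tau_i/\tau_j)^{1/2}\|a^j\|_*$. For $i<j$, the second gives, at every point,
\[
\|\tau_i^{1/2}\Pi_i\tilde M^j\|_4\lesssim(\tau_j/\tau_i)^{1/4}\bigl(\Pi_i[(a^j)^2]\bigr)^{1/2}.
\]
Since $\Pi_i$ is a contraction on $L^{3/2}(\R,L^2(\T))$, we have in both cases
$\|\tau_i^{1/2}\Pi_i\tilde M^j\|_*\lesssim2^{-|i-j|/4}\|a^j\|_*$. Let $\tilde M$ be any finite sum of the $\tilde M^j$.
The inequalities of Minkowski and Jensen, followed by Young's inequality on $\ell^2$, yield
\begin{equation}\label{e:l2}
\|\beta_{\tilde M}\|^2_{L^3(\Omega\times\R)}\le2\sum_i\|\tau_i^{1/2}\Pi_i\tilde M\|_*^2\lesssim\sum_j\|a^j\|_*^2,
\end{equation}
where $j$ runs over the indices occurring in $\tilde M$.

For $m=0$, \eqref{e:grad} gives $a^j\lesssim\tau_j^{1/4}t^{-1/4}$, and the first claim follows.
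For $m=1$, we use \eqref{e:grad} and H\"older's inequality with $\frac14=\frac29+\frac1{36}$ to get
\[
a^j\lesssim\|c^j\|_{9/2}+\tau_j^{1/4}t^{-1/2}\mathbf 1_{t>\tau_j},\qquad
\|a^j\|_*\lesssim\|c^j\|_{L^{9/2}(\Omega\times[0,T]\times\T)}+\tau_j^{1/12}.
\]
By Lemma~\ref{l:square}, the last expression is bounded in $\ell^{9/2}$. Hence $\sum_{j\le J}\|a^j\|_*^2\lesssim J^{5/9}$,
and \eqref{e:l2} gives $\E\int\beta_{M'}^3\lesssim J^{5/6}$.

Finally, \eqref{e:MR} and \eqref{e:order} show that
\[
|R'^j|\lesssim c^j\Bigl[\tau_j^{-1/2}|U^j|\bigl(\tau_j^{-1/4}+|\dx Y^j|\bigr)+\tau_j^{-1/4}|\dx U^j|\Bigr].
\]
By \eqref{e:U} and \eqref{e:grad}, the bracket is $O(t^{-1/2})$ in $L^{18}(\Omega)$. Since $\frac12=\frac49+\frac1{18}$,
Lemma~\ref{l:square} gives
\[
\|R'_t(x)\|_2\lesssim t^{-1/2}\sum_{j\le J}\|c^j(t,x)\|_{9/4}\lesssim t^{-1/2}J^{5/9}.
\]
Thus $\E\|R'_t\|_{L^2}^{3/2}\lesssim t^{-3/4}J^{5/6}$, which is integrable in $t$.
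\end{proof}

\subsection{The equation for the difference}

\begin{proof}[Proof of Proposition~\ref{p:comp}]
If $k=\infty$, we replace it by a finite index $k\ge J$ so large that $\sup_t|\CI_h(u)_t-\CI^k_h(u)_t|_4\le\tau_J$.
We do the same for $\bar k$. Set
\[
w_t=S_t(u_0-\bar u_0)+\CI^k_h(u)_t-\CI^{\bar k}_{\bar h}(\bar u)_t,\qquad y=X^J-\bar X^J,\qquad e=y-w.
\]
Write $\tau=\tau_J\wedge t$. Since $y_t-(u_t-\bar u_t)=S_{t-t_J}(v-\bar v)_{t_J}-(v-\bar v)_t$, we have
\begin{equation}\label{e:e}
|(u_t-\bar u_t-w_t)\mathbf 1_{t\le\vartheta}|_4\le2\tau_J,\qquad
|e_t\mathbf 1_{t\le\vartheta}|_4\lesssim\tau^{3/4}t^{-1/4}+\tau_J.
\end{equation}

For $\theta\in[0,1]$, the process $u^\theta=\theta u+(1-\theta)\bar u$ is admissible, with the same bound $L$.
Put $X=\theta X^J+(1-\theta)\bar X^J$. Dropping the subscript $\tau$ on $f$ and $g$, and summing over repeated indices,
\[
\frac d{d\theta}\bigl(f_i(X)+g_{il}(X)\dx X_l\bigr)
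=\dx\bigl(g_{im}(X)y_m\bigr)+\bigl[\partial_mf_i(X)+(\partial_mg_{il}-\partial_lg_{im})(X)\,\dx X_l\bigr]y_m.
\]
This is Cartan's homotopy formula. With $f'_{im}=\partial_mf_i$ and $g'_{iml}=\partial_mg_{il}-\partial_lg_{im}$, it gives
\[
N^J_h(u)-N^J_h(\bar u)=\dx(Ay)+By,\qquad A=\int_0^1g_\tau(X)\,d\theta,\qquad B=\int_0^1N'^J(u^\theta)\,d\theta.
\]
We have $|A|\le L$ and, by \eqref{e:h} and \eqref{e:grad}, $|B_t|_4\lesssim\tau^{-1/2}t^{-1/4}$.
Expanding $N'^J=N'^0+R'+M'$ and integrating in $\theta$ gives a decomposition $B=B_0+R+M$.
Since $X^0_t=S_tu_0$, we have $|B_0|\lesssim t^{-3/4}$. By Lemma~\ref{l:neg} and convexity,
\begin{equation}\label{e:CM}
\CM:=\int\bigl(\beta_M^3+\|R_t\|_{L^2}^{3/2}\bigr)\,dt\qquad\text{satisfies}\qquad\E\CM\lesssim J^{5/6}.
\end{equation}

By construction, $\partial_tw=\dx^2w+\dx(Aw)+Bw+E_0+\dx E_1+E_2$, where $E_1=Ae$ and
\[
E_0=Be+N^J_{h-\bar h}(\bar u)+\sum_{J<j\le k}R^j-\sum_{J<j\le\bar k}\bar R^j,\qquad
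E_2=\sum_{J<j\le k}M^j-\sum_{J<j\le\bar k}\bar M^j.
\]
Here the barred terms are those of $(\bar h,\bar u)$. By \eqref{e:e}, we have
$|B_te_t\mathbf 1_{t\le\vartheta}|_2\lesssim\tau_J^{1/4}t^{-3/4}$ and $|A_te_t\mathbf 1_{t\le\vartheta}|_2\lesssim\tau_J^{3/4}t^{-1/4}$.
By \eqref{e:MRbound}, $\sum_{j>J}|R^j_t|_2\lesssim\tau_J^{1/4}t^{-1/2}$, and likewise for $\bar R^j$.
Using Lemma~\ref{l:neg} for $E_2$, we see that
\[
\CE=\|w_0\|_{L^2}+\|t^{3/8}E_0\|_{L^2_\vartheta}+\|E_1\|_{L^2_\vartheta}+\|\beta_{E_2}\|_{L^2(\R)}+\|u-\bar u-w\|_{L^2_\vartheta}
\]
satisfies $\E\CE\lesssim\eps$.

Now fix a realisation. Replacing $E_0$ and $E_1$ by zero after time $\vartheta$ does not change the solution of the linear equation
on $[0,\vartheta]$. Proposition~\ref{p:linear} below therefore gives $\|u-\bar u\|_{L^2_\vartheta}\le C\CE\exp(C\CM^{8/9})$.
By \eqref{e:CM} and Jensen's inequality,
\[
\E\log\bigl(1+\eps^{-1}\|u-\bar u\|_{L^2_\vartheta}\bigr)\lesssim\E\CM^{8/9}+\eps^{-1}\E\CE\lesssim J^{20/27}\le J^{3/4}.\qedhere
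\]
\end{proof}

\appendix
\section{A bound for linear systems}

This appendix is deterministic. Recall the definition \eqref{e:beta} of $\beta_M$.

\begin{proposition}\label{p:linear}
Let $A$ and $B=B_0+R+M$ be measurable matrix fields on $[0,T]\times\T$, with $|A|\le L$, $|B_0|\le Lt^{-3/4}$ and $R,M$ bounded.
Let $w_0\in L^2$, let $t^{3/8}E_0$ and $E_1$ belong to $L^2_T$, and let $E_2$ be bounded. Then the solution
$w\in\CC([0,T],L^2)\cap L^2([0,T],H^1)$ of
\[
\partial_tw=\dx^2w+\dx(Aw)+Bw+E_0+\dx E_1+E_2
\]
satisfies $\|w\|_{L^2_T}\le C_L\,\CE\exp(C_L\CM^{8/9})$, where
\[
\CM=\int\bigl(\beta_M^3+\|R_t\|^{3/2}_{L^2}\bigr)dt,\qquad
\CE=\|w_0\|_{L^2}+\|t^{3/8}E_0\|_{L^2_T}+\|E_1\|_{L^2_T}+\|\beta_{E_2}\|_{L^2(\R)}.
\]
The constant does not depend on the supremum norms of $R$, $M$ and $E_2$.
\end{proposition}

Existence and uniqueness of $w$ are classical, since $B\in L^1([0,T],L^\infty)$ and $E_0\in L^1([0,T],L^2)$.
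We use two facts about the uncentred maximal function $\phi^*$ of an integrable function $\phi\ge0$ on $\R$.
First, the weight $\lambda=(1+\phi^*)^{8/9}$ satisfies $\lambda^*\le C\lambda$ almost everywhere, with a universal constant \cite{CR80}.
Second, it follows that the Hilbert transform $H$ and the maximal operator are bounded on $L^2(\lambda\,dt)$ and on $L^2(\lambda^{-1}dt)$, again with
universal constants \cite{Muc72,HMW73}.

\begin{proof}
\emph{The weight.} Extend $A$, $B$ and the forcing by zero for $t>T$, and extend $w$ by the heat flow. For $\kappa\ge1$ to be chosen, let
\[
\phi(t)=\beta_M(|t|)^3+\|R_{|t|}\|_{L^2}^{3/2}+|t|^{-27/32}\mathbf 1_{|t|\le T},\qquad
\lambda=\kappa(1+\phi^*)^{8/9},\qquad\Lambda(t)=\int_0^t\lambda.
\]
The weak $(1,1)$ bound for the maximal function gives $\Lambda(T)\lesssim\kappa(1+\CM^{8/9})$. For almost every $t>0$,
\begin{equation}\label{e:lambda}
t^{-3/4}\mathbf 1_{t\le T}\le\lambda/\kappa,\qquad\beta_M^2+\|R_t\|_{L^2}\le2(\lambda/\kappa)^{3/4}.
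\end{equation}
Implicit constants below do not depend on $\kappa$. For functions on $\R\times\T$, define
\[
\|z\|_\CH^2=\int\bigl(\|\dx z_t\|_{L^2}^2+\lambda\|z_t\|_{L^2}^2\bigr)dt,\qquad
\tn z^2=\|z\|_\CH^2+\bigl\||\partial_t|^{1/2}z\bigr\|_{L^2}^2.
\]
The Hilbert transform in time is bounded for both norms. Write $(\delta_iz)_t=z_{t+\tau_i}-z_t$. We have
\begin{equation}\label{e:GN}
\sum_i\tau_i^{-1}\|\delta_iz\|_{L^2}^2\lesssim\tn z^2,\qquad
\int_0^\infty\bigl(\beta_M^2+\|R_t\|_{L^2}\bigr)\|z_t\|_{L^4}^2\,dt\lesssim\kappa^{-3/4}\|z\|_\CH^2.
\end{equation}
The first bound is Plancherel's theorem. The second follows from \eqref{e:lambda} and the Gagliardo--Nirenberg inequality
$\|z\|_{L^4}^2\lesssim\|z\|_{L^2}^{3/2}\|z\|_{H^1}^{1/2}$.

\smallskip
\emph{The terms $M$ and $E_2$.} Let $\theta_i$ be the delay by $\tau_i$. Then $\Pi_{i-1}=\frac12(1+\theta_i)S_{\tau_i}\Pi_i$, so
\[
\Pi_i-\Pi_{i-1}=\bigl[(1-S_{\tau_i})+\tfrac12(1-\theta_i)S_{\tau_i}\bigr]\Pi_i.
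\]
Since $\Pi_iM\to M$ weakly-$*$ in $L^\infty$, we obtain for integrable $\chi$
\begin{equation}\label{e:pair}
\scal{M,\chi}=\tau_0^{-1/2}\scal{b_0,\chi}
+\sum_{i\ge1}\tau_i^{-1/2}\Bigl(\scal{b_i,(1-S_{\tau_i})\chi}-\tfrac12\scal{S_{\tau_i}b_i,\delta_i\chi}\Bigr).
\end{equation}
All pairings are over $(0,\infty)\times\T$. For $1<q\le2$ and functions on $\T$,
\begin{equation}\label{e:LP}
\sum_i\tau_i^{-1}\|(1-S_{\tau_i})\chi\|_{L^q}^2\lesssim\|\dx\chi\|_{L^q}^2.
\end{equation}
This is the Littlewood--Paley embedding $W^{1,q}\subset B^1_{q,2}$, written in terms of the heat semigroup.

Take $\chi=\varphi\otimes z$ in \eqref{e:pair}. For the first term of the sum, use \eqref{e:LP} with $q=\frac43$ and
\[
\|\dx\chi\|_{L^{4/3}}\le\|\dx\varphi\|_{L^2}\|z\|_{L^4}+\|\varphi\|_{L^4}\|\dx z\|_{L^2}.
\]
For the second, use $(\delta_i\chi)_t=\varphi_t\otimes(\delta_iz)_t+(\delta_i\varphi)_t\otimes z_{t+\tau_i}$ and the first bound in \eqref{e:GN}.
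The shift in $z_{t+\tau_i}$ is the reason for the delayed terms in \eqref{e:beta}. By the Cauchy--Schwarz inequality in $i$ and $t$,
\begin{equation}\label{e:form}
|\scal{Mz,\varphi}|\lesssim\tn z\Bigl(\int\beta_M^2\|\varphi_t\|_{L^4}^2\Bigr)^{1/2}
+\tn\varphi\Bigl(\int\beta_M^2\|z_t\|_{L^4}^2\Bigr)^{1/2}\lesssim\kappa^{-3/8}\tn z\,\tn\varphi.
\end{equation}

Next apply \eqref{e:pair} to $E_2$ and $\chi=e^{-\Lambda}\varphi$. Since $\lambda^*\lesssim\lambda$, we have
$|\delta_ie^{-\Lambda}|\lesssim1\wedge\tau_i\lambda$ for $t>0$. Moreover $\sum_i\tau_i^{-1}(1\wedge\tau_i\lambda)^2\lesssim\lambda$.
Therefore $\sum_i\tau_i^{-1}\|\delta_i\chi\|^2_{L^2(t>0)}\lesssim\tn\varphi^2$. With \eqref{e:LP} for $q=2$, this gives
\begin{equation}\label{e:E2}
|\scal{e^{-\Lambda}E_2,\varphi}|\lesssim\|\beta_{E_2}\|_{L^2}\tn\varphi.
\end{equation}

\smallskip
\emph{The energy estimates.} Let $z=e^{-\Lambda}w$ for $t\ge0$, and extend it to an even function of time. For $t>0$,
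\[
\partial_tz-\dx^2z+\lambda z=\Phi:=\dx(Az)+Bz+e^{-\Lambda}(E_0+\dx E_1+E_2).
\]
We bound the term containing $A$ by means of $\lambda\ge\kappa$, those containing $B_0$ and $E_0$ by \eqref{e:lambda}, and the one containing $R$ by \eqref{e:GN}.
Together with \eqref{e:form} and \eqref{e:E2}, this yields
\begin{equation}\label{e:Phi}
|\scal{\Phi,\varphi}|\lesssim\bigl(\kappa^{-3/8}\tn z+\CE\bigr)\tn\varphi.
\end{equation}

We check that $\tn z$ is finite. We have $z\in\CH$, since $w$ is bounded in $L^2(\T)$ and $\int_0^\infty\lambda e^{-2\Lambda}=\frac12$.
As $R$, $M$ and $E_2$ are bounded, the equation shows that $\partial_tz$ lies in $L^2(\R,H^{-1})+L^2(\lambda^{-1}dt,L^2)$.
The even extension creates no singular term at $t=0$. Mollifications in time converge in this space and in $\CH$.
Applying Plancherel's theorem to them and passing to the limit gives
\[
\bigl\||\partial_t|^{1/2}z\bigr\|_{L^2}^2=2|\scal{\partial_tz,Hz}|<\infty,
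\]
where we used that both $\partial_tz$ and $Hz$ are odd.

Testing the equation against $z$ and against $Hz$ now gives
\[
\|z\|_\CH^2=\|w_0\|_{L^2}^2+2\scal{\Phi,z},\qquad
\bigl\||\partial_t|^{1/2}z\bigr\|_{L^2}^2\lesssim\|z\|_\CH^2+|\scal{\Phi,Hz}|.
\]
By \eqref{e:Phi}, we get $\tn z^2\lesssim\CE^2+\kappa^{-3/8}\tn z^2+\CE\tn z$. For $\kappa$ large, depending only on $L$, $T$ and $n$, it follows that
$\tn z\lesssim\CE$. Since $\|w\|_{L^2_T}\le e^{\Lambda(T)}\tn z$, the proof is complete.
\end{proof}

\end{document}
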